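\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,hyperref,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ques}{Question}[section]
\newcommand*{\N}{\mathbb{N}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\one}{\mathbf{1}}
\newcommand*{\eps}{\varepsilon}

\title{Deterministic approximation of partition functions and graph polynomials without a degree bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Patel and Regts showed that, for a large class of graph polynomials, a zero-free disk yields a deterministic approximation algorithm. The exponent in its running time grows with the maximum degree. We prove a version of their theorem that has no degree hypothesis. It approximates the first $m$ inverse power sums of the roots to within $\eta$, in time polynomial in $2^m$, $1/\eta$ and the size of the input.

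As a consequence we obtain a deterministic fully polynomial-time approximation scheme for the ferromagnetic Ising model in any fixed nonzero field, on all graphs and with arbitrary couplings. The best previous deterministic running time was quasi-polynomial. We also remove the degree from the exponent for the Tutte polynomial, edge-coloring models, independence polynomials and spin models on hypergraphs of fixed rank, and counting in a local lemma regime.

This goes beyond recent work of Yin and Zhang on weak pairwise interactions. Our main tool derandomizes importance sampling whenever the samples come from a Markov chain on a tree and the weight is a product of factors of bounded arity.
\end{abstract}

\section{Introduction}
Many counting problems on graphs amount to evaluating a graph polynomial, known in statistical physics as a partition function. Exact evaluation is usually \#P-hard, so one looks for approximations. Markov chains often give randomized algorithms that run in polynomial time on all graphs. The two main deterministic methods, correlation decay \cite{W} and Barvinok's Taylor approximation \cite{B}, typically do so only when the degree is bounded.

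Barvinok's method needs a zero-free disk and the first $m=O(\ln(n/\eps))$ inverse power sums of the roots. The main theorem of Patel and Regts \cite[Theorem 3.1]{PR} computes these sums for every bounded induced graph counting polynomial (BIGCP) by listing the connected vertex sets of size $O(m)$. A graph of maximum degree $\Delta$ can have $n\Delta^{\Theta(m)}$ such sets, so the listing alone takes time $(n/\eps)^{\Theta(\ln\Delta)}$.

Very recently Yin and Zhang \cite{YZ} removed $\Delta$ from the exponent for the hard-core and zero-field Ising models in their uniqueness regimes, and for colorings with at least $(2+\delta)\Delta$ colors. They treat pairwise spin systems in which the total interaction at each vertex is at most a small constant, by compressing the sums that arise in a tree recursion, and then extrapolate. This is the work closest to ours.

In this paper we prove a general theorem on inverse power sums, Theorem~\ref{thm:main}, in which the degree plays no role. Instead of listing the connected sets, we ask for a way of sampling them along a tree, and we then remove the randomness. The interactions may be complex and may involve any fixed number of vertices. The total interaction at a vertex may be unbounded.

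The proof combines several ingredients. One is a greedy choice of few vectors with a prescribed average. This is the constructive form of Maurey's empirical method, also called kernel herding \cite{CWS}, and it is the compression step of \cite{YZ}. There the necessary inner products are computed by dynamic programming. Here they are instances of the original problem with smaller arity, and we use induction, in the spirit of the Cauchy--Schwarz arguments for low-degree polynomials \cite{Vio}. We also use the combinatorics of heaps \cite{Vie}, Penrose's tree identity \cite{P}, and an idea from lower bounds on the number of spanning trees \cite{A,K}.

We now state the applications, for which we need a definition.

\begin{df}
A \emph{multiplicative $\eps$-approximation} to $Z\in\C\setminus\{0\}$ is a number $Ze^{\xi}$ with $|\xi|\le\eps$. An \emph{FPTAS} is a deterministic algorithm that computes one in time $(L/\eps)^{O(1)}$, where $L$ is the length of the input. The exponent may depend only on parameters that are declared fixed.
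\end{df}

The maximum degree $\Delta$ is not fixed in any of our theorems. Graphs are simple, and numerical inputs have rational real and imaginary parts. The \emph{rank} of a hypergraph is the size of its largest edge.

\subsection{The ferromagnetic Ising model}
Let $G=(V,E)$ have edge weights $b_{uv}\in(0,1]$ and fields $\lambda_v\in\C$. Put $b_{uv}=1$ if $uv\notin E$, and define
\begin{equation}\label{eq:ising}
Z_I(G)(\lambda):=\sum_{S\subseteq V} b(S)\prod_{v\in S}\lambda_v,\qquad b(S):=\prod_{u\in S,\ v\notin S}b_{uv}.
\end{equation}
Jerrum and Sinclair \cite{JS} gave a randomized polynomial-time algorithm for all graphs when the $\lambda_v$ have a common positive value. Lee and Yang \cite{LY} proved that $Z_I(G)(\lambda)\ne0$ if $|\lambda_v|<1$ for all $v$. Liu, Sinclair and Srivastava \cite{LSS} combined this with the method of \cite{PR} to get an FPTAS for bounded degree graphs. On general graphs that approach takes quasi-polynomial time. The Ising results of Yin and Zhang \cite{YZ} and of Yi \cite{Yi} concern couplings of order $1/\Delta$ and $1/n$ respectively.

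In Section~\ref{sec:ising} we prove the following result, which restricts neither the graph nor the couplings.

\begin{theorem}\label{thm:ising}
Fix $\delta\in(0,1)$. There is an FPTAS for $Z_I(G)(\lambda)$ that accepts any graph $G$, any weights $b_{uv}\in(0,1]$ and any complex fields with $|\lambda_v|\le1-\delta$ for all $v$.
\end{theorem}

\begin{rem}
The running time is $(L/(\delta\eps))^{O(1/\delta)}$ with an absolute implied constant. Exchanging $S$ and $V\setminus S$ gives the same result when $|\lambda_v|\ge(1-\delta)^{-1}$ for all $v$.
\end{rem}

\subsection{The independence polynomial and the Tutte polynomial}
The independence polynomial of a hypergraph $H$ is $Z(H)(\lambda):=\sum_I\lambda^{|I|}$, where $I$ runs over the vertex sets that contain no edge. Improving on \cite{GMPST}, Bencs and Buys \cite{BB} showed that $Z(H)(\lambda)\neq0$ if $H$ has maximum degree at most $\Delta$, where $\Delta\ge2$, and $|\lambda|<\lambda^*(\Delta):=(\Delta-1)^{\Delta-1}/\Delta^\Delta$.

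\begin{theorem}\label{thm:ind}
Fix $r\in\N$ and $\delta\in(0,1)$. There is an FPTAS for $Z(H)(\lambda)$ on hypergraphs of rank at most $r$ and maximum degree at most $\Delta$, for all $\Delta\ge2$ and all complex $\lambda$ with $|\lambda|\le(1-\delta)\lambda^*(\Delta)$.
\end{theorem}

The case $r=2$ can also be deduced from \cite{YZ} by extrapolation, so the new cases are $r\ge3$.

The Tutte polynomial is $Z_T(G)(q,w):=\sum_{A\subseteq E}q^{k(A)}w^{|A|}$, where $k(A)$ counts the components of $(V,A)$. In \cite{PR} it is approximated for large $|q|$ with an exponent of order $\Delta\ln\Delta$.

\begin{theorem}\label{thm:tutte}
Fix $\delta\in(0,1)$. There is an FPTAS for $Z_T(G)(q,w)$ on the following inputs: a graph $G$ of maximum degree $\Delta\ge1$, a complex number $w\neq0$, a number
\[
K\ge\Delta|w|\max\{1,|1+w|\}^{(\Delta-1)/2}
\]
such that all roots of $Z_T(G)(\cdot,w)$ have modulus at most $K$, and a complex number $q$ with $|q|\ge K/(1-\delta)$.
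\end{theorem}

\begin{rem}
Bounds on the roots for every $w$ are given in \cite{JPS}. One may take $K=6.91\Delta|w|$ if $|1+w|\le1$. For the chromatic polynomial, where $w=-1$, one may take $K=4.25\Delta$ by \cite{BR}.
\end{rem}

\subsection{Spin models and edge-coloring models}
A spin model on a hypergraph $(V,E)$ consists of tables $A_e:[k]^e\to\C$ for $e\in E$. Its partition function is $\sum_{\sigma:V\to[k]}\prod_{e}A_e(\sigma|_e)$. For graphs and symmetric tables, Barvinok and Sober\'on \cite{BS} showed that it is nonzero if all entries are within $0.34/\Delta$ of $1$.

\begin{theorem}\label{thm:spin}
Fix $r\in\N$ and $\delta\in(0,1)$. There is an FPTAS for spin models on hypergraphs of rank at most $r$ and maximum degree $\Delta$ whose entries are within $1/(12r\Delta)$ of $1$. For graphs and symmetric tables this bound may be replaced by $(1-\delta)0.34/\Delta$. The number $k$ is part of the input.
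\end{theorem}

Again the pairwise case overlaps with \cite{YZ}.

An edge-coloring model on a graph consists of functions $h^v:\N^k\to\C$ for $v\in V$. Its partition function is $\sum_{\phi:E\to[k]}\prod_vh^v(\phi_v)$, where $\phi_v\in\N^k$ counts the edges of each color at $v$. Regts \cite{R} showed that it is nonzero if all values are within $0.35/(\Delta+1)$ of $1$. Each factor now involves up to $\Delta$ variables, and the exponent in \cite{PR} grows linearly with $\Delta$.

\begin{theorem}\label{thm:edge}
Fix $k\in\N$ and $\delta\in(0,1)$. There is an FPTAS for $k$-color edge-coloring models on graphs of maximum degree $\Delta$ whose values are within $(1-\delta)0.35/(\Delta+1)$ of $1$.
\end{theorem}

\subsection{Counting in the local lemma regime}
Consider independent random variables with finite ranges and a family of bad events, given by tables. Suppose that each event depends on at most $r$ variables, has probability at most $\rho$, and shares variables with at most $\Delta$ other events. Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ} approximate the probability that no bad event occurs when $4e\rho(\Delta+1)^2\le1$. Their deterministic algorithm has an exponent that grows with $\Delta$ and with the size of the ranges. Under a stronger condition we remove both dependencies.

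\begin{theorem}\label{thm:lll}
Fix $r\in\N$. There is an FPTAS for the probability that no bad event occurs, on all instances with $12\rho(\Delta+1)^3\le1$.
\end{theorem}

For example, this counts the proper $q$-colorings of $r$-uniform hypergraphs of maximum degree $d$ whenever $q^{r-1}\ge12(rd)^3$.

\subsection{Organization}
Section~\ref{sec:avg} contains the derandomization result, and Section~\ref{sec:coef} uses it to prove the main theorem. The applications are proved in Sections~\ref{sec:ising}--\ref{sec:lll}. Section~\ref{sec:conclude} lists some questions.

\section{Approximating averages of local functions}\label{sec:avg}
In this section we show how to compute deterministically certain expectations that one would normally estimate by sampling. Let $\Omega=\Omega_1\times\dots\times\Omega_N$ be a product of finite sets.

\begin{df}\label{df:local}
A \emph{tree measure} on $\Omega$ is a distribution of the form
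\[
\nu(x)=P_1(x_1)\prod_{i=2}^NP_i(x_{\pi(i)},x_i),
\]
where $\pi(i)<i$, $P_1$ is a probability vector and the other $P_i$ are stochastic matrices. We call $x_1$ the \emph{root} and say that $x_i$ is \emph{attached} to $x_{\pi(i)}$.

A function $F:\Omega\to\C$ is \emph{$r$-local} if it is given as
\[
F=\one[H=0]\prod_eF_e,\qquad H=\sum_eH_e .
\]
Here the $F_e$ are complex-valued, the $H_e$ are integer-valued, and each depends on at most $r$ coordinates. We require that $H\ge0$ wherever $\prod_eF_e\neq0$. The \emph{size} of $(\nu,F)$ is the total length of the tables of all $P_i$, $F_e$ and $H_e$, with the values of the $H_e$ written in unary.
\end{df}

Independent coordinates can be added to any tree measure. A product of $r$-local functions is $r$-local, since we may add their functions $H$. The sets of coordinates on which the factors depend need not have any relation to the tree.

\begin{theorem}\label{thm:avg}
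Fix $r\in\N$ and $\theta\in(0,1]$. There is a deterministic algorithm with the following property. Given a tree measure $\nu$ and an $r$-local function $F$ of size $L$, a number $B\ge1$ with $\E_\nu|F|^{1+\theta}\le B$, and $\eta\in(0,1)$, it computes $\E_\nu F$ with additive error at most $\eta$ in time $(LB/\eta)^{O(1)}$.
\end{theorem}

\subsection{Factors of modulus at most one}
We begin with the standard greedy selection (cf.\ \cite{CWS,YZ}), in a form that tolerates errors.

\begin{lemma}\label{lem:greedy}
Let $(g_\xi)_{\xi\in\Xi}$ be finitely many vectors of norm at most $1$ in an inner product space, and let $g$ be their mean under a distribution $\mu$ on $\Xi$. Given $\mu$, an integer $M\ge1$, and all $\langle g_\xi,g_{\xi'}\rangle$ to within $1/(2M)$, we can find $\xi_1,\dots,\xi_M$ with
\[
\Big\|\frac1M\sum_{t=1}^Mg_{\xi_t}-g\Big\|\le\frac4{\sqrt M},
\]
in time polynomial in $M$ and the length of these data.
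\end{lemma}
\begin{proof}
The vectors $h_\xi=g_\xi-g$ have norm at most $2$, and we know their inner products to within $2/M$. Having chosen $\xi_1,\dots,\xi_t$ with $t<M$, put $u_t=h_{\xi_1}+\dots+h_{\xi_t}$. The numbers $\Re\langle h_\xi,u_t\rangle$ have mean zero under $\mu$, and we know them to within $2$. Let $\xi_{t+1}$ minimize the estimate. Its true value is then at most $4$, so $\|u_{t+1}\|^2\le\|u_t\|^2+12$. Hence $\|u_M\|\le4\sqrt M$.
\end{proof}

\begin{lemma}\label{lem:bounded}
Fix $r\in\N$. If $F=\prod_eF_e$ is $r$-local and $|F_e|\le1$ for all $e$, then $\E_\nu F$ can be computed to within $\eta$ in time $(L/\eta)^{O(1)}$.
\end{lemma}
\begin{proof}
We use induction on $r$. For $r=1$ we sum out $x_N,\dots,x_1$ in turn and obtain the exact value. So let $r\ge2$, and put $q=\max_i|\Omega_i|$ and $M=\lceil(4Nq/\eta)^2\rceil$.

We construct distributions $\nu_N,\dots,\nu_1$ on $\Omega$. At stage $\ell$, each coordinate with index above $\ell$ \emph{belongs} to its nearest ancestor with index at most $\ell$. For each $j\le\ell$ we store a table that maps $\Omega_j\times[M]$ to assignments of the coordinates belonging to $j$. To draw from $\nu_\ell$, draw $x_1,\dots,x_\ell$ from their marginal under $\nu$, draw $\omega_1,\dots,\omega_\ell\in[M]$ uniformly and independently, and read the other coordinates from the entries $(x_j,\omega_j)$ of the tables. Thus $\nu_N=\nu$, and $\E_{\nu_1}F$ is a sum of at most $qM$ explicit terms.

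Suppose that $\nu_\ell$ has been constructed, with $\ell\ge2$, and let $j=\pi(\ell)$. Let $U$ consist of $\ell$ and the coordinates belonging to $j$ or to $\ell$. Put
\[
\xi=(\omega_j,x_\ell,\omega_\ell),\qquad y=\big(x_1,\dots,x_{\ell-1},(\omega_i)_{i<\ell,\,i\ne j}\big).
\]
Given $x_j=a$, the variable $\xi$ is independent of $y$ and has an explicit distribution $\mu_a$ on at most $qM^2$ values. The pair $(a,\xi)$ determines the coordinates in $U$, and $y$ determines all the others.

Let $F^0(y)$ be the product of the factors that involve no coordinate in $U$. Let $g_{a,\xi}(y)$ be $\one[x_j=a]$ times the product of the other factors, with the coordinates in $U$ set according to $(a,\xi)$. Then $|F^0|\le1$, $|g_{a,\xi}|\le1$ and
\begin{equation}\label{eq:split}
\E_{\nu_\ell}F=\sum_{a\in\Omega_j}\E_y\big[F^0(y)\,\E_{\xi\sim\mu_a}g_{a,\xi}(y)\big].
\end{equation}

Regard each pair $(x_i,\omega_i)$ in $y$ as one coordinate. Then $y$ is drawn from a tree measure whose coordinates take at most $qM$ values. Each $F_e$ occurring in $g_{a,\xi}$ has at least one argument fixed, and each of its other arguments is a function of one coordinate of $y$. So $g_{a,\xi}\overline{g_{a,\xi'}}$ is an $(r-1)$-local function with factors of modulus at most one, of size $(L/\eta)^{O(1)}$. By induction we can compute all the inner products $\E_y[g_{a,\xi}\overline{g_{a,\xi'}}]$ to within $1/(2M)$.

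For each $a$ we apply Lemma~\ref{lem:greedy} to $\mu_a$ and store the $M$ resulting assignments of $U$ in the new table of $j$. This defines $\nu_{\ell-1}$. The expectation $\E_{\nu_{\ell-1}}F$ is given by \eqref{eq:split} with $\mu_a$ replaced by the uniform distribution on the chosen list. By Cauchy--Schwarz it differs from $\E_{\nu_\ell}F$ by at most $4q/\sqrt M\le\eta/N$.

The total error is therefore at most $\eta$. We made $(L/\eta)^{O(1)}$ calls to the algorithm for $r-1$, each with size and inverse accuracy $(L/\eta)^{O(1)}$. This gives the running time.
\end{proof}

\subsection{Proof of Theorem \ref{thm:avg}}
The individual factors may now be exponentially large. We deal with this by moving their moduli into phases.

Write $F_e=U_e\exp(J_e)$ with $J_e$ real, where $|U_e|=1$ if $F_e\ne0$, and $U_e=J_e=0$ otherwise. Note that $|J_e|=O(L)$. Put $A=\lceil(4B/\eta)^{1/\theta}\rceil$ and $\gamma=\eta/(4AL)$. Choose integer tables $h_e$ with $|J_e-\gamma h_e|\le\gamma$, and set
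\[
h=\sum_eh_e,\qquad\psi(H,h)=\one[H=0]\min\{A,e^{\gamma h}\},\qquad\tilde F=\psi(H,h)\prod_eU_e .
\]
Capping $|F|$ at $A$ changes the mean by at most $\E[|F|\one[|F|>A]]\le BA^{-\theta}\le\eta/4$. The function $t\mapsto\min\{A,e^t\}$ is $A$-Lipschitz, so the rounding costs at most $AL\gamma=\eta/4$. Hence $|\E F-\E\tilde F|\le\eta/2$.

Both $H$ and $h$ take values in $[-R,R]$ for some integer $R=(LB/\eta)^{O(1)}$. Let $\zeta$ be a primitive $(2R+1)$th root of unity. The discrete Fourier transform gives $\psi(H,h)=\sum_{a,b=0}^{2R}c_{ab}\zeta^{aH+bh}$ with $|c_{ab}|\le A$. Therefore
\[
\E\tilde F=\sum_{a,b}c_{ab}\,\E\Big[\prod_eU_e\cdot\prod_e\zeta^{aH_e}\cdot\prod_e\zeta^{bh_e}\Big].
\]
It suffices to know each expectation on the right to within $\eta/(4A(2R+1)^2)$. This is provided by Lemma~\ref{lem:bounded}, after the factors have been rounded to rational points of the closed unit disk. For these factors and for the $c_{ab}$, $O(\ln(LB/\eta))$ bits of precision are enough. \qed

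\section{Computing inverse power sums}\label{sec:coef}
We now define our class of polynomials and state the main theorem. An input of length $L$ specifies a linearly ordered set $V$ of $n\le L$ \emph{sites}, with a reflexive and symmetric relation called \emph{conflict}. Write $N(S)$ for the set of sites in conflict with some site of $S$, and let $D\ge1$ be a given upper bound for all $|N(v)|$. Two sets $S,S'$ are \emph{compatible} if $S'\cap N(S)=\emptyset$.

Each nonempty $S\subseteq V$ has a polynomial weight $W(S)=\sum_{i\ge1}W_i(S)z^i$. The associated \emph{polymer polynomial} is
\begin{equation}\label{eq:polymer}
p(z):=\sum_\Gamma W(\Gamma),\qquad W(\Gamma):=\prod_{S\in\Gamma}W(S),
\end{equation}
where $\Gamma$ runs over the families of pairwise compatible nonempty sets. Its \emph{inverse power sums} are $p_k:=\sum_\zeta\zeta^{-k}$, summed over the roots of $p$. Since $p(0)=1$, we have $zp'/p=-\sum_{k\ge1}p_kz^k$.

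\begin{df}\label{df:samplable}
A \emph{sampler} consists of the transition matrices of a tree measure whose root ranges over $V$, an $r$-local function $F$, and a list of sites $v_1,\dots,v_s$. The site $v_1$ is the root, each $v_j$ is a function of one coordinate, and the $v_j$ are distinct wherever $F\ne0$. We write $\E_v$ for the expectation when the root is $v$.

A class of polymer polynomials is \emph{samplable} if there are constants $\alpha,\beta,r\in\N$ and $\theta\in(0,1]$ as follows. For each input and each $i\ge1$ we can list, in time $\beta^iL^\beta$, at most $\beta^i$ samplers, said to have \emph{degree} $i$. Each has at most $\alpha i$ sites, and
\begin{itemize}
\item[(i)] for all $v\in S\subseteq V$, the sum of $\E_v\big[F\cdot\one[\{v_1,\dots,v_s\}=S]\big]$ over these samplers equals $D\,W_i(S)$;
\item[(ii)] each of these samplers satisfies $\E_v|F|^{1+\theta}\le\beta^i$ for all $v\in V$.
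\end{itemize}
\end{df}

\begin{theorem}\label{thm:main}
For every samplable class there is a deterministic algorithm which, given an input of length $L$, $m\in\N$ and $\eta\in(0,1)$, computes $p_1,\dots,p_m$ to within $\eta$ in time $(2^mL/\eta)^{O(1)}$. The exponent depends only on $\alpha,\beta,r$ and $\theta$.
\end{theorem}

Barvinok's argument \cite{B} turns this into an approximation algorithm.

\begin{cor}\label{cor:main}
Suppose in addition that $p$ has degree at most $d$ and no roots in the open unit disk. If $|t|\le1-\delta$, then we can compute a multiplicative $\eps$-approximation to $p(t)$ in time $(Ld/(\delta\eps))^{O(1/\delta)}$.
\end{cor}
\begin{proof}
We have $\ln p(t)=-\sum_kp_kt^k/k$ and $|p_k|\le d$. For $m=\lceil\delta^{-1}\ln(3d/(\delta\eps))\rceil$, the terms with $k>m$ contribute at most $\eps/3$. Apply Theorem~\ref{thm:main} with $\eta=\eps/(3m)$ and exponentiate.
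\end{proof}

\begin{rem}
Let $p(G)=\sum_{S\subseteq V}\sum_i\lambda_{G[S],i}z^i$ be a BIGCP in the sense of \cite{PR}. By M\"obius inversion the inner sum is multiplicative over the components of $G[S]$. So $p(G)$ has the form \eqref{eq:polymer}, where equal or adjacent vertices conflict. Suppose that $|\lambda_{H,i}|\le2^{O(i)}$ and that $\Delta$ is fixed. Then the class is samplable: for each $s\le\alpha i$ and $j\le(e\Delta)^s$, take the sampler that outputs the $j$th connected $s$-set containing the root. In this way Corollary~\ref{cor:main} recovers the approximation algorithm of \cite{PR}. The gain comes from samplers whose constants do not involve $\Delta$.
\end{rem}

\begin{rem}
Unlike in \cite{PR}, the sums $p_k$ are only approximated. Exact values for the independence polynomial would count the independent sets of size $m$ in any graph in time $2^{O(m)}n^{O(1)}$, and this problem is \#W[1]-hard \cite{FG}.
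\end{rem}

\subsection{Two identities}
For $A\subseteq V$ let $Z_A$ be the sum \eqref{eq:polymer} restricted to families whose members avoid $A$, so that $Z_\emptyset=p$. Write $N(\Gamma)=\bigcup_{S\in\Gamma}N(S)$. The following identities underlie the expansion of $\ln p$ in heaps \cite{Vie}.

\begin{lemma}
We have
\begin{equation}\label{eq:deriv}
zp'=\sum_S\sum_i iW_i(S)z^i\,Z_{N(S)}
\end{equation}
and, for every $A\subseteq V$,
\begin{equation}\label{eq:ie}
Z_A=\sum_\Gamma(-1)^{|\Gamma|}W(\Gamma)Z_{N(\Gamma)},
\end{equation}
where $\Gamma$ runs over the compatible families all of whose members meet $A$.
\end{lemma}
\begin{proof}
The first identity is the product rule. For the second, the indicator that no member of a family $\Gamma'$ meets $A$ equals $\sum(-1)^{|\Gamma|}$, summed over the subfamilies $\Gamma\subseteq\Gamma'$ all of whose members meet $A$. Multiply by $W(\Gamma')$ and sum over $\Gamma'$. For fixed $\Gamma$, the family $\Gamma'\setminus\Gamma$ is an arbitrary compatible family avoiding $N(\Gamma)$.
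\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We will write $p_k$ as a combination of $2^{O(k)}$ expectations to which Theorem~\ref{thm:avg} applies.

A \emph{plan} of degree $k$ consists of a sequence of samplers, of degrees $i_1,\dots,i_t$ with sum $k$, together with \emph{anchors} $a_2\le\dots\le a_t$. Here we concatenate the lists of sites of the samplers into one list $v_1,v_2,\dots$ of length at most $\alpha k$, and $a_j$ is a position in this list that belongs to one of the first $j-1$ samplers. There are at most $2^k\beta^k2^{(\alpha+1)k}$ plans of degree $k$.

The first sampler has \emph{level} $1$, and the level of the $j$th is one more than that of the sampler containing position $a_j$. As the anchors are nondecreasing, so are the levels. Thus plans can be built one level at a time.

A plan defines a tree measure. The root $u_1$ of the first sampler is uniform in $V$. For $j\ge2$ the root $u_j$ of the $j$th sampler is uniform in $N(v_{a_j})$. Each sampler then runs from its own root on its own coordinates. Let $S_j$ be its set of sites and $F_j$ its function. Let $\chi$ be the indicator of the following conditions:
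\begin{itemize}
\item[(a)] $u_1$ is the least site of $S_1$;
\item[(b)] sets $S_j$ on the same level are pairwise compatible;
\item[(c)] for $j\ge2$, $a_j$ is the first position on the preceding level whose site conflicts with $S_j$, and $u_j$ is the least site of $S_j\cap N(v_{a_j})$;
\item[(d)] if $a_j=a_{j+1}$, then $u_j<u_{j+1}$.
\end{itemize}
Each of these is a conjunction of conditions on at most three sites. Therefore
\[
\Phi:=\chi\prod_{j=1}^tF_j\prod_{j=2}^t\frac{|N(v_{a_j})|}{D}
\]
is $\max\{r,3\}$-local, and its size is $(2^kL)^{O(1)}$. Integrating out the samplers from last to first and using (ii) gives $\E|\Phi|^{1+\theta}\le\beta^k$. We claim that
\begin{equation}\label{eq:plans}
p_k=\frac nD\sum_{\text{plans of degree }k}(-1)^t\,i_1\,\E\Phi .
\end{equation}

To see this, fix the first $l\ge1$ levels of a plan and values for all their coordinates, such that the corresponding factors of $\Phi$ are nonzero. Let $\Gamma$ be the family of sets on level $l$. For each way of completing the plan, take the conditional expectation of the remaining factors of $\Phi$, and multiply it by $-z^i$ for each added sampler of degree $i$. Let $\Sigma$ be the sum of these terms, a formal power series. We show that $\Sigma=Z_{N(\Gamma)}/p$ modulo $z^c$, by induction on $c$, for all such choices at once.

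Adding nothing contributes $1$, which settles $c=1$. Otherwise level $l+1$ produces a nonempty compatible family $\Gamma'$ whose members meet $N(\Gamma)$. For each such family, (c) determines the anchor and the root of every member. The members are disjoint, so the order of the anchors and (d) determine the order of the members. The probability of each prescribed root, multiplied by $|N(v_{a_j})|/D$, is $1/D$.

Level $l+1$ carries a positive power of $z$. So by induction the later levels contribute $Z_{N(\Gamma')}/p$ to the order that we need, however $\Gamma'$ was produced. We may thus sum over the samplers on level $l+1$ using (i), and \eqref{eq:ie} gives
\[
\Sigma=1+\sum_{\Gamma'\neq\emptyset}(-1)^{|\Gamma'|}W(\Gamma')\frac{Z_{N(\Gamma')}}p=\frac{Z_{N(\Gamma)}}p .
\]
Applying (a) and (i) to the first level, and then \eqref{eq:deriv}, we find
\[
\sum_{\text{plans}}(-1)^{t-1}i_1z^{i_1+\dots+i_t}\E\Phi=\frac Dn\sum_S\sum_iiW_i(S)z^i\frac{Z_{N(S)}}p=\frac Dn\cdot\frac{zp'}p .
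\]
This proves \eqref{eq:plans}. For each $k\le m$ we now apply Theorem~\ref{thm:avg} to every plan, with accuracy $\eta/(nk)$ divided by the number of plans. \qed

\section{The ferromagnetic Ising model}\label{sec:ising}
Here we prove Theorem~\ref{thm:ising}. Put $\mu_v=\lambda_v/(1-\delta)$ and $p(z)=Z_I(G)(z\mu)$. By the Lee--Yang theorem $p$ has no roots in the open unit disk, and we want $p(1-\delta)$. So by Corollary~\ref{cor:main} it suffices to show that these polynomials form a samplable class.

For $S\subseteq V$, declare each pair $uv$ in $S$ \emph{open} independently with probability $1-b_{uv}^2$. Let $c(S)$ be the probability that the open pairs connect $S$. Then $p$ is the polymer polynomial in which conflict is equality, $D=1$ and
\begin{equation}\label{eq:isingW}
W(S)=z^{|S|}\,b(S)\,c(S)\prod_{v\in S}\mu_v .
\end{equation}
Indeed, let $S_1,\dots,S_t$ be a partition of a set $U$. Then $\prod_jb(S_j)$ equals $b(U)$ times the product of $b_{uv}^2$ over the pairs that join different parts. So $\prod_jb(S_j)c(S_j)$ is $b(U)$ times the probability that the $S_j$ are the open components of $U$. Summing over all partitions gives $b(U)$.

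The difficulty is that the total interaction at a vertex is unbounded, so that a sampler is unlikely to find any one prescribed spanning tree of $S$. We will spread the weight of $S$ over many spanning trees by letting each vertex point to a random neighbor, as in \cite{A,K}.

\subsection{Searching a connected graph}\label{subsec:search}
Let $A$ be a connected graph on a set $S\subseteq V$ of size $s$. Suppose that some of its vertices each \emph{point} to one of their neighbors, and call an edge \emph{picked} if one end points to the other.

The \emph{search} from $v\in S$ lists the vertices as $v_1=v,v_2,\dots,v_s$. In step $i\ge2$ it considers the edges $v_au$ with $a<i$ and $u$ not yet listed, and gives such an edge the \emph{key} $(a,u)$. If any of these edges is picked, it takes the picked one with the lexicographically least key. Otherwise it takes the edge with the least key, and the step is called a \emph{link}. In both cases $(\pi(i),v_i)$ is defined to be the chosen key.

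Put $f(i)=j$ if $v_i$ points to $v_j$, and $f(i)=0$ if $v_i$ points nowhere. We call $(\pi,f)$ the \emph{pattern}. It determines which steps are links, since the edge taken in a link is not picked. Cutting $1,\dots,s$ just before each link divides it into \emph{blocks}.

\begin{lemma}\label{lem:patterns}
The keys increase along the links, and also along the other steps. Moreover, the pattern lies in a set $\mathcal P_s$ of size at most $512^s$ that can be listed in time $2^{O(s)}$. In every member of $\mathcal P_s$, the function $\pi$ is nondecreasing on each of the two kinds of step, and no picked edge joins two blocks.
\end{lemma}
\begin{proof}
Let $i<i'$ be steps of the same kind. If $\pi(i')<i$, then the edge taken in step $i'$ was a candidate in step $i$, so its key is larger. Otherwise $\pi(i')\ge i>\pi(i)$. This proves the first statement. There are thus at most $2^s$ choices for the set of links and at most $4^s\cdot4^s$ choices for $\pi$.

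The blocks are the components of the graph of picked edges, and the steps that are not links form a spanning tree of each block. A block with $b$ vertices has at most $b$ pointers, of which at least $b-1$ lie on this tree. So $f$ is described by two bits for each tree edge, recording which ends point along it, and two bits for each vertex, marking the tail and the head of the one possible extra pointer in its block. This gives at most $16^s$ choices. Let $\mathcal P_s$ consist of the patterns so described that have the stated properties.
\end{proof}

\subsection{The weight of a search}
Put $a_{uv}=1-b_{uv}$, so that $a_{vv}=0$, and put $d_v=\sum_ua_{uv}\le n-1$. Give each ordered pair $(u,v)$ of distinct vertices of $S$ an independent \emph{time} $\tau(u,v)\in\{0,\dots,n\}$. Each value below $n$ has probability $a_{uv}/n$, and the value $n$ has probability $b_{uv}$. Call $uv$ open if $\tau(u,v)<n$ or $\tau(v,u)<n$. This has probability $1-b_{uv}^2$, as required.

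Let $\sigma(u)$ be the least of the times $\tau(u,v)$, with $\sigma(u)=n$ if $S=\{u\}$. If $\sigma(u)<n$, let $u$ point to the least $v$ that attains it. If the open graph is connected, run the search from a given vertex $v_1$. Its \emph{outcome} $x$ consists of the pattern, the list $v_1,\dots,v_s$ and the numbers $\sigma_i=\sigma(v_i)$. Then $c(S)$ is the sum of $\Pr[x]$ over all outcomes that list $S$ starting from $v_1$.

\begin{lemma}\label{lem:isinglocal}
Fix a pattern in $\mathcal P_s$. Then $b(S)\Pr[x]$, where $S=\{v_1,\dots,v_s\}$, is a $5$-local function of the coordinates $(v_i,\sigma_i)$ that can be written down in polynomial time. Here its value is taken to be $0$ if the $v_i$ are not distinct.
\end{lemma}
\begin{proof}
For distinct $v_i$ we have $b(S)=\prod_i\prod_{u\in V}b_{v_iu}\big/\prod_{i\ne j}b_{v_iv_j}$, which is $2$-local.

The outcome $x$ is impossible unless the following hold: the $v_i$ are distinct; $f(i)=0$ exactly when $\sigma_i=n$; the keys increase along each kind of step; and $(\pi(i),v_i)\le(a,v_j)$ whenever $i$ is not a link and $\{a,j\}$ is a picked edge with $a<i\le j$. These conditions are $2$-local. When they hold, $x$ occurs if and only if
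\begin{itemize}
\item[(1)] $\tau(v_i,v_{f(i)})=\sigma_i$ whenever $f(i)\ne0$;
\item[(2)] $\tau(v_i,v_j)\ge\sigma_i$ for all $j\ne i$, with strict inequality if $f(i)\ne0$ and $v_j<v_{f(i)}$;
\item[(3)] $v_{\pi(i)}v_i$ is open for every link $i$;
\item[(4)] $v_av_j$ is not open if $(a,v_j)<(\pi(i),v_i)$ for some link $i\le j$.
\end{itemize}
Since keys increase along the links, only the last link $i\le j$ matters in (4). So for $a<j$ the conditions on $\tau(v_a,v_j)$ and $\tau(v_j,v_a)$ are determined by the coordinates with indices $a,j,f(a),f(j)$ and $i$. The times are independent, so $\Pr[x]$ is the product of the probabilities of these conditions over all pairs $a<j$.
\end{proof}

Next we compare this weight with a branching process. Let $m(\sigma)=1/n$ for $\sigma<n$ and $m(n)=1$, and define
\[
\kappa(u,v)=\frac{a_{uv}}{4(1+d_v)},\qquad
\gamma(u)=\prod_{v\in V}\frac1{1+\kappa(u,v)},\qquad
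Q_v(\sigma)=\frac{(1+d_v)\,m(\sigma)}{9\,(1+\sigma d_v/(4n))^2}.
\]
For a fixed pattern, and for vertices $v_i$ that need not be distinct, put
\[
R(x)=\prod_{i=2}^s\kappa(v_{\pi(i)},v_i)\prod_{i=1}^s\gamma(v_i)^2Q_{v_i}(\sigma_i)
\]
if $v_i<v_{i'}$ for all steps $i<i'$ of the same kind with $\pi(i)=\pi(i')$. Otherwise put $R(x)=0$.

\begin{lemma}\label{lem:dominate}
For a fixed pattern and fixed $v_1$ we have $\sum_xR(x)\le1$. Moreover, $b(S)\Pr[x]\le900^sR(x)$ for every $x$.
\end{lemma}
\begin{proof}
Comparing with an integral and using $1+d_v\le n$, we get
\[
\sum_{\sigma=0}^n\frac{m(\sigma)}{(1+\sigma d_v/(4n))^2}\le\frac1n+\frac1{1+d_v/4}+\frac1{(1+d_v/4)^2}\le\frac9{1+d_v}.
\]
So $\sum_\sigma Q_v(\sigma)\le1$. For each $u$ and $c\ge0$, the sum of $\prod_{j}\kappa(u,u_j)$ over $u_1<\dots<u_c$ is at most $1/\gamma(u)$. Each node of the tree $\pi$ has two kinds of children, so summing from the leaves to the root proves the first claim.

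For the second claim we may assume that $\Pr[x]>0$. Put $t_i=\sigma_i/n$, $d_i=d_{v_i}$ and $o_i=\sum_{u\notin S}a_{v_iu}$. If $x$ occurs, then the edge of each link has a time below $n$ in some direction. We take a union bound over the at most $2^s$ choices of these directions.

Call an ordered pair \emph{special} if it is a pointer or a chosen direction of a link. A pointer $(u,v)$ has its prescribed time with probability $a_{uv}/n$. A chosen direction $(u,v)$ has a time below $n$ with probability $a_{uv}$. Any other pair $(v_i,v_j)$ has time at least $\sigma_i$ with probability $1-t_ia_{v_iv_j}\le\exp(-t_ia_{v_iv_j})$. There are at most $2s$ special pairs, and every tree edge carries one. Since $a_{uv}\le1$, it follows that
\[
\Pr[x]\le(2e^2)^s\prod_{i=2}^sa_{v_{\pi(i)}v_i}\prod_{i=1}^sm(\sigma_i)e^{-t_i(d_i-o_i)} .
\]
Also $b(S)\le\prod_ie^{-o_i}$. The number $t_i(d_i-o_i)+o_i$ is at least $t_id_i$ and at least $o_i$, so it is at least their average. Hence
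\[
b(S)\Pr[x]\le(2e^2)^s\prod_{i=2}^sa_{v_{\pi(i)}v_i}\prod_{i=1}^sm(\sigma_i)e^{-t_id_i/2}e^{-o_i/2}.
\]
As $e^{-y/2}\le(1+y/4)^{-2}$ for $y\ge0$, we have $m(\sigma_i)e^{-t_id_i/2}\le9Q_{v_i}(\sigma_i)/(1+d_i)$. Separating $v\in S$ from $v\notin S$ gives
\[
\sum_{u\in S}\sum_{v\in V}\kappa(u,v)\le\frac s4+\frac14\sum_io_i,
\qquad\text{and so}\qquad
\prod_ie^{-o_i/2}\le e^{s/2}\prod_i\gamma(v_i)^2 .
\]
Finally $a_{v_{\pi(i)}v_i}/(1+d_i)=4\kappa(v_{\pi(i)},v_i)$ for $i\ge2$, and $1/(1+d_1)\le1$. The order condition in the definition of $R$ holds by Lemma~\ref{lem:patterns}. The claim follows because $2e^2\cdot9\cdot4\cdot e^{1/2}<900$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ising}}
For $s\le n$ we construct one sampler of degree $s$ for each pattern in $\mathcal P_s$. Its root is $v_1$, and to the root we attach the coordinate $(v_1,\sigma_1)$, which has index $1$. For $i\ge2$ we take the coordinate $(v_{\pi(i)},v_i,\sigma_i)$. We attach it to the coordinate of the previous step of the same kind with the same value of $\pi$, if there is one, and to the coordinate with index $\pi(i)$ otherwise.

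Then $R$ is a product of nonnegative functions, each depending on one coordinate and the coordinate to which it is attached. These functions also force the copies of each $v_i$ to agree. Summing out from the leaves and normalizing gives stochastic matrices such that, with root $v$, the probability of $x$ is $R(x)/R_v$, where $R_v=\sum_xR(x)$. Rows of total weight zero are filled in arbitrarily. Define
\[
F(x)=R_{v_1}\,\frac{b(S)\Pr[x]}{R(x)}\prod_{i=1}^s\mu_{v_i},
\]
where $1/R$ is formed factor by factor, with $1/0$ read as $0$.

By Lemma~\ref{lem:isinglocal}, $F$ is $5$-local. By Lemma~\ref{lem:dominate}, $|F|\le900^s$, and $R(x)>0$ for every outcome of positive probability. So (ii) of Definition~\ref{df:samplable} holds with $\theta=1$, and (i) follows from \eqref{eq:isingW}. The class is therefore samplable with absolute constants, and Corollary~\ref{cor:main} completes the proof. \qed

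\section{The independence polynomial and the Tutte polynomial}\label{sec:ind}
In the remaining applications the weight of a set decays like a power of the degree, and simpler samplers suffice.

\subsection{Sampling connected sets}
Without pointers, the search of Subsection~\ref{subsec:search} is breadth-first search. Let $\pi$ be nondecreasing with $\pi(i)<i$. There are at most $4^s$ such functions. Call a list $v_1,\dots,v_s$ \emph{sorted} for $\pi$ if its entries are distinct and $v_i<v_{i+1}$ whenever $\pi(i)=\pi(i+1)$. The next lemma is a form of Penrose's identity \cite{P}.

\begin{lemma}\label{lem:bfs}
Let $A$ be a graph on $\{v_1,\dots,v_s\}$. Then $A$ is connected and its search from $v_1$ produces $\pi$ and $v_1,\dots,v_s$ if and only if the list is sorted for $\pi$ and, for each $i\ge2$, the first neighbor of $v_i$ in the list is $v_{\pi(i)}$.
\end{lemma}
\begin{proof}
Necessity follows from the choice of the least key and Lemma~\ref{lem:patterns}. Conversely, suppose that $v_1,\dots,v_{i-1}$ have been listed, and let $v_av_j$ be an edge with $a<i\le j$. Then $a\ge\pi(j)\ge\pi(i)$. If $a=\pi(i)$, then $\pi(j)=\pi(i)$ and so $v_j\ge v_i$. Hence $(\pi(i),v_i)$ is the least key.
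\end{proof}

Now let $\Lambda$ be a graph on the sites whose closed neighborhoods have size at most $D$. Let $\varphi:2^V\to\C$ be such that $\varphi(S)$ is the product of its values on the components of $\Lambda[S]$. Then
\begin{equation}\label{eq:phi}
p(z)=\sum_{S\subseteq V}\varphi(S)z^{|S|}
\end{equation}
is a polymer polynomial. Equal or adjacent sites conflict, and $W(S)$ is $\varphi(S)z^{|S|}$ for connected $S$ and $0$ otherwise.

For each $\pi$ as above, choose $v_i$ uniformly from $N(v_{\pi(i)})$. Let $\chi_\pi$ be $\prod_{i\ge2}(|N(v_{\pi(i)})|/D)$ times the indicator of the conditions of Lemma~\ref{lem:bfs} for $A=\Lambda[\{v_1,\dots,v_s\}]$. This is a $2$-local function with values in $[0,1]$. For $v\in S$ and $|S|=s$ the lemma gives
\begin{equation}\label{eq:bfs}
\sum_\pi\E_v\big[\chi_\pi\one[\{v_1,\dots,v_s\}=S]\big]=D^{1-s}\,\one[\Lambda[S]\text{ is connected}].
\end{equation}

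\begin{lemma}\label{lem:connected}
Fix $r$. Suppose that for each $s\le n$ we can, in polynomial time, extend these tree measures by further coordinates and write down an $r$-local function $F'$ such that
\[
\E[F'\mid v_1,\dots,v_s]=D^s\varphi(\{v_1,\dots,v_s\})
\]
for all distinct $v_1,\dots,v_s$. Then the samplers with $F=\chi_\pi F'$ satisfy (i) of Definition~\ref{df:samplable}. If $|F'|\le C^s$ for a constant $C$, then the polynomials \eqref{eq:phi} are samplable.
\end{lemma}
\begin{proof}
The first statement follows from \eqref{eq:bfs}. For the second, note that $|F|^2\le C^{2s}$.
\end{proof}

We also record a standard zero-free disk.

\begin{lemma}\label{lem:kp}
If $|\varphi(S)|\le(11D)^{-|S|}$ for all $S$, then \eqref{eq:phi} has no roots in the closed unit disk.
\end{lemma}
\begin{proof}
By Koteck\'y and Preiss \cite{KP}, $p(z)\ne0$ if for each $S$ the sum of $|W(S')|e^{|S'|}$ over the sets $S'$ incompatible with $S$ is at most $|S|$. Each site lies in at most $(eD)^{s-1}$ connected sets of size $s$, by \cite[Lemma 2.1]{BCKL}. So the sum is at most $|S|e^{-1}\sum_{s\ge1}(e^2/11)^s<|S|$.
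\end{proof}

\subsection{Proofs of Theorems \ref{thm:ind} and \ref{thm:tutte}}
\begin{proof}[Proof of Theorem \ref{thm:ind}]
Join two vertices in $\Lambda$ if they lie in a common edge of $H$, and take $D=r\Delta$. Put $\varphi(S)=\lambda^*(\Delta)^{|S|}$ if $S$ is independent and $\varphi(S)=0$ otherwise. Then $p(z)=Z(H)(\lambda^*(\Delta)z)$, which has no roots in the open unit disk by \cite{BB}. Independence is a conjunction of conditions on at most $r$ of the $v_i$. So $F'=D^s\varphi(\{v_1,\dots,v_s\})$ is $r$-local on distinct lists, and $|F'|\le r^s$ because $\lambda^*(\Delta)\le1/\Delta$. Now apply Lemma~\ref{lem:connected} and Corollary~\ref{cor:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tutte}]
The polynomial $p(z)=(z/K)^nZ_T(G)(K/z,w)$ has no roots in the open unit disk, and we need $p(K/q)$. Splitting $A$ into components shows that it is a polymer polynomial in which conflict is equality and $D=1$. For $|S|=s\ge2$ the only nonzero coefficient of $W(S)$ is
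\[
W_{s-1}(S)=K^{1-s}\sum_Aw^{|A|},
\]
where $A$ runs over the connected spanning subgraphs of $G[S]$. Singletons have weight $0$.

Group the subgraphs $A$ by the result of their search. By Lemma~\ref{lem:bfs}, for $j<i$ the pair $v_jv_i$ is absent from $A$ if $j<\pi(i)$, present if $j=\pi(i)$, and unrestricted otherwise. So for each $\pi$ we choose $v_i$ uniformly from the closed neighborhood of $v_{\pi(i)}$ in $G$, and take
\[
F=\one[\text{the list is sorted for }\pi]\prod_{i=2}^s\frac{(1+\deg v_{\pi(i)})\,w}{K}\prod_{\substack{\pi(i)<j<i\\ v_jv_i\in E}}(1+w).
\]
These samplers have degree $s-1$, are $2$-local and satisfy (i). The graph $G[S]$ has at most $s\min\{\Delta,s-1\}/2\le(s-1)(\Delta+1)/2$ edges. Thus the last product has at most $(s-1)(\Delta-1)/2$ factors, and the assumption on $K$ gives $|F|\le2^{s-1}$ on the support of the sampler. Corollary~\ref{cor:main} applies with $\alpha=2$.
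\end{proof}

\section{Spin models and edge-coloring models}\label{sec:spin}
\begin{proof}[Proof of Theorem \ref{thm:spin}]
The sites are the edges, two of them are adjacent in $\Lambda$ if they intersect, and $D=r\Delta$. Let $t=11/12$ in the first case of the theorem. In the second let $t=1-\delta$ and $r=2$. Put $X_e=(A_e-1)/t$, so that $|DX_e|\le1$, and $\varphi(S)=\E_\sigma\prod_{e\in S}X_e(\sigma|_e)$ for a uniformly random coloring $\sigma$. The partition function is $k^{|V|}p(t)$. The polynomial $p$ has no roots in the open unit disk, by Lemma~\ref{lem:kp} in the first case and by \cite{BS} in the second.

Add the colors of all vertices as independent coordinates, and let $F'=\prod_iDX_{v_i}(\sigma|_{v_i})$. This is the product, over all $i$ and all $e\in E$, of the factor that equals $DX_e(\sigma|_e)$ if $v_i=e$ and $1$ otherwise. So $F'$ is $(r+1)$-local, and Lemma~\ref{lem:connected} and Corollary~\ref{cor:main} apply.
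\end{proof}

For edge-coloring models the function $h^v$ has too many arguments to be a single factor. We let the sampler guess the color counts. This is where the moment condition (ii) is needed, rather than a uniform bound.

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Take $\Lambda=G$ and $D=\Delta+1$. Put $g_v=(h^v-1)/(1-\delta)$, so that $|Dg_v|\le1$, and $\varphi(S)=\E_\phi\prod_{v\in S}g_v(\phi_v)$ for a uniformly random $\phi$. The partition function is $k^{|E|}p(1-\delta)$, and $p$ has no roots in the open unit disk by \cite{R}.

For $a\in\N^k$ with sum $|a|\le\deg v$, let $\bar g_v(a)$ be the mean of $g_v(a+a')$, where $a'$ counts $\deg v-|a|$ independent uniform colors. For other $a$ put $\bar g_v(a)=0$. As $k$ is fixed, these numbers can be computed in polynomial time.

Add independent uniform colors $c_{ij}=c_{ji}\in[k]$ for $i<j\le s$. Also add independent vectors $a_1,\dots,a_s\in\{0,\dots,s\}^k$, drawn from the distribution $Q(a)$ proportional to $\prod_{c\in[k]}(a(c)+1)^{-2}$. Note that $1/Q(a)\le2^k(|a|+1)^{2k}$. Writing $\mathbf e_c$ for the $c$th unit vector, set
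\[
H=\sum_{i=1}^s\Big\|a_i-\sum_{j\ne i}\one[v_iv_j\in E]\,\mathbf e_{c_{ij}}\Big\|^2,\qquad
F'=\one[H=0]\prod_{i=1}^s\frac{D\,\bar g_{v_i}(a_i)}{Q(a_i)} .
\]
Expanding the squares shows that $F'$ is $5$-local. Let $S=\{v_1,\dots,v_s\}$ have size $s$. The condition $H=0$ says that $a_i$ counts the colors on the edges of $G[S]$ at $v_i$. Every other edge meets at most one vertex of $S$. Hence $\E[F'\mid v_1,\dots,v_s]=D^s\varphi(S)$, and (i) holds by Lemma~\ref{lem:connected}.

To check (ii), take $\theta=1/(2k)$ and write $d_S(u)$ for the degree of $u$ in $G[S]$. By \eqref{eq:bfs},
\[
\E_v|\chi_\pi F'|^{1+\theta}\le D^{1-s}\,2^{s/2}\sum_S\prod_{u\in S}(d_S(u)+1),
\]
where $S$ runs over the connected sets of size $s$ that contain $v$. For $s=1$ this is $\sqrt2$. For $s\ge2$ the product is at most $2^s\prod_ud_S(u)$, and $\prod_ud_S(u)$ is the number of ways in which every vertex of $S$ can point to a neighbor in $S$. The search of Subsection~\ref{subsec:search} encodes $S$ and its pointers by a pattern in $\mathcal P_s$ and one of at most $\Delta^{s-1}$ lists. So the moment is at most $(2\sqrt2\cdot512)^s$, and Corollary~\ref{cor:main} applies.
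\end{proof}

\section{The local lemma regime}\label{sec:lll}
Our expansion over independent sets of bad events is related to the $2$-tree expansion of \cite{LWYZZ}, but is cruder.

\begin{proof}[Proof of Theorem \ref{thm:lll}]
Discard the events of probability zero and order the others. These are the sites. Let $X_c$ be the indicator of the event $c$, and let $G$ join two events if they share a variable. For an independent set $I$ of $G$, let $I^+$ be the set of events that have a smaller neighbor in $I$. The greedy algorithm, run in increasing order on a set $U$, selects the independent set $I$ exactly when $I\subseteq U\subseteq I\cup I^+$. Grouping the terms of inclusion--exclusion accordingly gives
\[
\prod_c(1-X_c)=\sum_{I\text{ independent}}(-1)^{|I|}Y_I,\qquad Y_I:=\prod_{c\in I}X_c\prod_{c\in I^+}(1-X_c).
\]
Put $\varphi(I)=(-12/11)^{|I|}\E Y_I$ for independent $I$, and $\varphi(I)=0$ otherwise. The probability that we want is $p(11/12)$.

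Let $\Lambda$ join events at distance at most $3$ in $G$, and take $D=(\Delta+1)^3$. For different components of $\Lambda[I]$, the functions $Y$ depend on disjoint sets of variables. So $\varphi$ is multiplicative over components. Also $|\varphi(I)|\le(12\rho/11)^{|I|}\le(11D)^{-|I|}$, so $p$ has no roots in the unit disk by Lemma~\ref{lem:kp}.

To apply Lemma~\ref{lem:connected}, attach to each $v_i$ an assignment $y_i$ of its variables, drawn conditionally on the event $v_i$. Add an independent sample $\omega$ of all the variables, with one coordinate for each. For $J\subseteq[s]$ let $\omega^J$ be obtained by overwriting $\omega$ with the $y_j$, $j\in J$, in increasing order of $j$. Put $I=\{v_1,\dots,v_s\}$ and
\begin{align*}
H&=\sum_{i=1}^s\ \sum_{c\in\{v_i\}^+}\ \sum_{\substack{J\subseteq[s]\\|J|\le r}}\ \sum_{J'\subseteq J}(-1)^{|J\setminus J'|}X_c(\omega^{J'}),\\
F'&=\one[H=0]\ \one[\text{no two of the }v_i\text{ share a variable}]\ \prod_{i=1}^s\Big(-\frac{12D}{11}\,\E X_{v_i}\Big).
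\end{align*}
Write the sum over $c$ as a sum over all events, with the indicator of $c\in\{v_i\}^+$. Then each term of $H$ depends on at most $3r+1$ coordinates, so $F'$ has polynomial size.

Suppose that the $v_i$ share no variables. Then at most $r$ of the $y_j$ affect a given event $c$, so the innermost sum would vanish for $|J|>r$. M\"obius inversion now gives
\[
H=\sum_i\sum_{c\in\{v_i\}^+}X_c(\omega^{[s]})\ge0 .
\]
Moreover, $\omega^{[s]}$ is distributed as the variables conditioned on all the events of $I$. Hence $F'$ is $(3r+1)$-local and $\E[F'\mid v_1,\dots,v_s]=D^s\varphi(I)$ for distinct $v_i$. As $|F'|\le1$, Lemma~\ref{lem:connected} and Corollary~\ref{cor:main} finish the proof.
\end{proof}

\section{Concluding remarks and open questions}\label{sec:conclude}
We have shown that the listing of connected sets in the method of Barvinok, Patel and Regts can be replaced by deterministic sampling. This takes the degree out of the exponent for the four families of partition functions studied in \cite{PR}. For the ferromagnetic Ising model it removes the degree from the problem altogether. We do not claim that every BIGCP is samplable with constants independent of $\Delta$.

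The method is not confined to disks. Suppose that a fixed polynomial $\phi$ with $\phi(0)=0$ maps the unit disk into a zero-free region of $p$. The first $m$ coefficients of $\ln p(\phi(z))$ are linear combinations of $p_1,\dots,p_m$ with coefficients of size $2^{O(m)}$, and Theorem~\ref{thm:main} can absorb this loss.

The exponent in Theorem~\ref{thm:ising} tends to infinity as the fields approach the unit circle. A similar obstacle arises for matchings at fixed activity, where the best deterministic algorithm that we know of for general graphs is quasi-polynomial \cite{YZ}.

\begin{ques}
Is there an FPTAS on all graphs for the zero-field ferromagnetic Ising model, or for the number of matchings?
\end{ques}

The induction in Lemma~\ref{lem:bounded} gives an exponent that is exponential in $r$. Also, Theorem~\ref{thm:lll} loses a factor of $\Delta$ against the condition of \cite{LWYZZ}.

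\begin{ques}
Does Theorem~\ref{thm:lll} remain true when $\rho\Delta^2$ is at most a small constant? Can its exponent be made independent of $r$?
\end{ques}

\begin{thebibliography}{99}\small
\bibitem{A} N. Alon, The number of spanning trees in regular graphs, \emph{Random Structures Algorithms} 1 (1990).
\bibitem{B} A. Barvinok, \emph{Combinatorics and Complexity of Partition Functions}, Springer, 2016.
\bibitem{BS} A. Barvinok and P. Sober\'on, Computing the partition function for graph homomorphisms, \emph{Combinatorica} 37 (2017).
\bibitem{BB} F. Bencs and P. Buys, Optimal zero-free regions for the independence polynomial of bounded degree hypergraphs, \emph{Random Structures Algorithms} 66 (2025).
\bibitem{BR} F. Bencs and G. Regts, Improved bounds on the zeros of the chromatic polynomial of graphs and claw-free graphs, arXiv:2505.04366.
\bibitem{BCKL} C. Borgs, J. Chayes, J. Kahn and L. Lov\'asz, Left and right convergence of graphs with bounded degree, \emph{Random Structures Algorithms} 42 (2013).
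\bibitem{CWS} Y. Chen, M. Welling and A. Smola, Super-samples from kernel herding, \emph{Proc.\ UAI} (2010).
\bibitem{FG} J. Flum and M. Grohe, The parameterized complexity of counting problems, \emph{SIAM J. Comput.} 33 (2004).
\bibitem{GMPST} D. Galvin, G. McKinley, W. Perkins, M. Sarantis and P. Tetali, On the zeroes of hypergraph independence polynomials, \emph{Combin. Probab. Comput.} 33 (2024).
\bibitem{JPS} B. Jackson, A. Procacci and A. D. Sokal, Complex zero-free regions at large $|q|$ for multivariate Tutte polynomials (alias Potts-model partition functions) with general complex edge weights, \emph{J. Combin. Theory Ser. B} 103 (2013).
\bibitem{JS} M. Jerrum and A. Sinclair, Polynomial-time approximation algorithms for the Ising model, \emph{SIAM J. Comput.} 22 (1993).
\bibitem{K} A. V. Kostochka, The number of spanning trees in graphs with a given degree sequence, \emph{Random Structures Algorithms} 6 (1995).
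\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, \emph{Comm. Math. Phys.} 103 (1986).
\bibitem{LY} T. D. Lee and C. N. Yang, Statistical theory of equations of state and phase transitions II, \emph{Phys. Rev.} 87 (1952).
\bibitem{LWYZZ} H. Liu, C. Wang, Y. Yin, Y. Zhang and C. Zhou, A counting and sampling Lov\'asz local lemma, arXiv:2608.08616.
\bibitem{LSS} J. Liu, A. Sinclair and P. Srivastava, The Ising partition function: zeros and deterministic approximation, \emph{J. Stat. Phys.} 174 (2019).
\bibitem{PR} V. Patel and G. Regts, Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials, \emph{SIAM J. Comput.} 46 (2017).
\bibitem{P} O. Penrose, Convergence of fugacity expansions for classical systems, in \emph{Statistical Mechanics: Foundations and Applications}, Benjamin, 1967.
\bibitem{R} G. Regts, Zero-free regions of partition functions with applications to algorithms and graph limits, \emph{Combinatorica} 38 (2018).
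\bibitem{Vie} G. X. Viennot, Heaps of pieces I: basic definitions and combinatorial lemmas, Lecture Notes in Math.\ 1234, Springer, 1986.
\bibitem{Vio} E. Viola, The sum of $d$ small-bias generators fools polynomials of degree $d$, \emph{Comput. Complexity} 18 (2009).
\bibitem{W} D. Weitz, Counting independent sets up to the tree threshold, \emph{Proc.\ STOC} (2006).
\bibitem{Yi} Z. Yi, Diffuse Gaussian truncation for deterministic approximate counting, arXiv:2609.04079.
\bibitem{YZ} Y. Yin and X. Zhang, Deterministic approximate counting beyond bounded degree, arXiv:2611.41741.
\end{thebibliography}
\end{document}
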